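# Graded rigidity of commuting automorphisms of compact abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** A mixing $\mathbb Z^d$-action by automorphisms of a compact abelian group has a canonical filtration by Krull dimension. We prove that every measurable equivariant map respects the zero-entropy part of this filtration and is affine along each of its layers. For zero-entropy actions, the associated graded dual module is therefore an invariant of measurable conjugacy, and all equidimensional actions are isomorphism rigid. No connectedness, finite-dimensionality, expansiveness or Noetherian hypothesis is needed. We also prove a Rudolph-type theorem in every entropy rank, for invariant measures with absolutely continuous spectrum.

## 1. Introduction

Throughout, $d\ge2$. An *algebraic action* is a $\mathbb Z^d$-action by continuous automorphisms of a compact metrizable abelian group $X$, equipped with Haar measure. Its dual $M=\widehat X$ is a module over $R=\mathbb Z[u_1^{\pm1},\dots,u_d^{\pm1}]$. Characters take values in $\mathbb T=\mathbb R/\mathbb Z$, and $e(t)=e^{2\pi it}$.

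### Previous results

On connected groups, topological conjugacy implies algebraic conjugacy [AP, Ar, B1]. The proof in [B1] uses van Kampen's theorem, which writes a continuous map $X\to\mathbb T$ as a character plus a null-homotopic map. Bhattacharya and Ward [BW] later showed that, for mixing Noetherian actions on connected groups, finite entropy characterizes topological rigidity.

The measurable problem is harder. Actions with completely positive entropy are Bernoulli [RS], so the question concerns mixing actions of zero entropy. Measurable conjugacies between these are known to be affine in the following cases:

* irreducible actions as in [KS], and actions on tori and solenoids [KKS, EL];
* zero-dimensional groups, under additional hypotheses on subactions [BS, E];
* a class of $\mathbb Z^3$-actions with an expanding and a triangular relation [EW];
* actions all of whose lower-rank subactions have completely positive entropy, and prime actions, $M=R/\mathfrak p$ [B3].

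The theorem in [B3] is the strongest general result known to me. Some restriction is necessary, since there are mixing zero-entropy actions that are measurably but not algebraically conjugate [B2].

### New results

For an element $a$ of an $R$-module, let $\dim a$ be the Krull dimension of $R/\operatorname{Ann}(a)$, with $\dim 0=-1$. Put
$$M_k=\{a\in M:\dim a\le k\},\qquad X_k=M_k^\perp .$$
Each $M_k$ is a submodule. If $X$ is mixing, then $X=X_0\supset X_1\supset\cdots$, and $X$ has zero entropy exactly when $X_{d-1}=0$. Call $X$ *equidimensional* if $X_{k-1}=X$ and $X_k=0$ for some $k$. This means that all associated primes of $M$ have the same dimension.

**Theorem A.** *Let $X,Y$ be algebraic actions with $X$ mixing, and let $\phi:X\to Y$ be measurable and equivariant almost everywhere. For each $1\le k\le d-1$ there is a continuous equivariant homomorphism*
$$\theta_k:X_{k-1}/X_k\longrightarrow Y_{k-1}/Y_k$$
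*such that, for every $h\in X_{k-1}$ and almost every $x$,*
$$\phi(x+h)=\phi(x)+\theta_k(h)\pmod{Y_k}.$$
*If $\phi$ is a measurable conjugacy, then every $\theta_k$ is an isomorphism.*

**Corollary B.** *Let $X$ be a mixing algebraic action of zero entropy.*

1. *The modules $M_k/M_{k-1}$, and hence the associated primes of $M$, are invariants of measurable conjugacy.*
2. *If $X$ is equidimensional, every measurable factor map from $X$ onto an algebraic action is almost everywhere affine.*
3. *Two countable products of equidimensional mixing zero-entropy actions, of arbitrary dimensions, are measurably conjugate if and only if they are algebraically conjugate.*

By [B2], the graded module in (1) cannot be replaced by $M$ in general.

Let $J\subset R$ be an ideal with $\dim R/J\le k$. A subgroup $\Lambda\le\mathbb Z^d$ of rank $k$ is *adapted to $J$* if it contains a subgroup $\Lambda_0$ of rank $k-1$ such that $(R/J)\otimes\mathbb Q$ is a finitely generated $\mathbb Q[\Lambda_0]$-module. This is a general position condition. Adapted subgroups always exist, by the construction in Lemma 8.

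**Theorem C.** *Let $1\le k\le d-1$, and suppose $\widehat Y$ is annihilated by an ideal $J$ with $\dim R/J\le k$. Let $\mu$ be an invariant probability measure on $Y$ whose spectrum, on the orthocomplement of the constants, is absolutely continuous. Let $H$ be the group of translations preserving $\mu$. Then the image of $\mu$ on $Y/H$ has zero entropy for every $\Lambda$ adapted to $J$.*

*If $\widehat Y=R/J$ with $J$ prime, then either $\mu$ is Haar measure or $\mu$ has zero entropy for every such $\Lambda$.*

Analogues of Rudolph's theorem [R] were known, with weaker assumptions on $\mu$, for solenoids [EL], for zero-dimensional groups [E], and for the class in [EW]. The new feature of Theorem C is that the group is unrestricted. For example, it covers the invertible extension of the action of $S$, $S+1$, $S+2$ on $\mathbb T^{\mathbb Z}$, where $S$ is the shift.

Both theorems follow from one criterion. Given a measure-preserving $\mathbb Z^d$-action $T$ on a standard probability space $\Omega$, the measurable maps $\Omega\to\mathbb T$ form an $R$-module, with $u^nF=F\circ T^n$.

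**Theorem D.** *Let $1\le k\le d-1$. Suppose $F:\Omega\to\mathbb T$ is annihilated by an ideal $J$ with $\dim R/J\le k$. Suppose that $c=\mathbb E\,e(F)\ne0$, and that $e(F)-c$ has absolutely continuous spectral measure. Then $F$ is measurable with respect to the Pinsker algebra $\Pi_\Lambda$ of every $\Lambda$ adapted to $J$.*

**What is not proved.** Schmidt's question whether all measurable conjugacies of mixing zero-entropy actions on *connected* groups are affine (see the last section of [EW]) is answered here only for equidimensional actions. Theorem A does not control how the coordinates in one layer depend on those in layers of smaller dimension.

**Method.** We observe the field $(F\circ T^n)_n$ on a large cylinder, after adding Gaussian noise that satisfies the same recurrences. Since $k<d$, a tangent strip of the cylinder has many more sites than the noise has degrees of freedom. The bias $c\ne0$ then lets us estimate the noise accurately. As a result, moving the cylinder by one step reveals almost no new information.

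The averaging in Lemma 2 goes back to Lyons [L], and half-space entropies appear in [E, EW]. The noise is an optimal design in the sense of Kiefer and Wolfowitz [KW]. The deduction of Theorem A is a Fourier form of Thouvenot's graph-joining argument, used in [KKS].

## 2. Standard facts

**Dimension.** A finitely generated domain has Krull dimension equal to its transcendence degree over the prime field, plus one if the characteristic is zero. Applying this to minimal primes shows that $\dim a$ does not increase when scalars are restricted from $R$ to $\mathbb Z[\Lambda]$.

**Entropy.** We use the following facts about algebraic actions of $\Lambda\cong\mathbb Z^j$; see [LSW] and [S, §§18–20].

* **(E1)** If every element of the dual has dimension at most $j-1$ over $\mathbb Z[\Lambda]$, the topological entropy is zero.
* **(E2)** A mixing action with dual $\mathbb Z[\Lambda]/\mathfrak q$, where $\mathfrak q$ is a prime of dimension at least $j$, has positive Haar entropy.
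* **(E3)** The Pinsker algebra of a mixing algebraic action is generated by a subgroup of characters.

**Information.** We use the chain rule and data processing for mutual information $I$, and Fano's inequality. We also use the Gaussian channel bound. Let $w$ have density proportional to $\exp(-q/2\varepsilon^2)$, where $q$ is a positive definite quadratic form on a finite-dimensional space. If $w$ is independent of $(\xi,\mathcal G)$ and $v$ is determined by $(\xi,\mathcal G)$, then
$$I(\xi;\,v+w\mid\mathcal G)\le \frac{\mathbb E\,q(v)}{2\varepsilon^2}.\tag{1}$$
Indeed, the right side is the mean relative entropy of the conditional law of $v+w$ with respect to the law of $w$.

## 3. Proof of Theorem D

### 3.1. The recurrences

Let $\Lambda_0\le\Lambda$ be as in the definition of an adapted subgroup, and put $s=k-1$. Since $k<d$, we can choose $\mathbf e_1\in\Lambda$ and $\mathbf e_2\in\mathbb Z^d$ so that
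$$\Gamma=\Lambda_0\oplus\mathbb Z\mathbf e_1\oplus\mathbb Z\mathbf e_2\cong\mathbb Z^s\times\mathbb Z^2 .$$
Write sites as $(x,m)$, and call $\mathbb Z^s\times\{m\}$ *row $m$*. For $n\in\Gamma$ set
$$y(n)=F\circ T^n,\qquad \zeta(n)=e(y(n))-c.$$
The stationary field $\zeta$ has a spectral density $\sigma\in L^1(\widehat\Gamma)$. In particular, its correlations tend to zero.

It suffices to show that the process $y$ restricted to $\Lambda_0\oplus\mathbb Z\mathbf e_1$ has zero entropy, because this group has finite index in $\Lambda$.

Polynomials act on fields by $(u^bv)(n)=v(n+b)$. Put $t_i=u^{\mathbf e_i}$. In $(R/J)\otimes\mathbb Q$, the element $t_i+t_i^{-1}$ is integral over $\mathbb Q[\Lambda_0]$. Clearing denominators and torsion gives polynomials
$$f_i\in\mathbb Z[\Lambda_0][t_i],\qquad f_iy=0\qquad(i=1,2),$$
of degrees $r_i\ge1$, whose leading and constant coefficients are nonzero integers.

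Let $Q=([0,r_1)\times[0,r_2))\cap\mathbb Z^2$ and $r=|Q|$. Iterating the recurrences gives
$$t^m\equiv\sum_{\nu\in Q}b_{m,\nu}\,t^\nu \pmod{(f_1,f_2)\mathbb Q[\Gamma]},\qquad b_{m,\nu}\in\mathbb Q[\Lambda_0].\tag{2}$$
For $|m|\le N$, the $b_{m,\nu}$ are supported in a ball of radius $O(N)$. Their coefficients have size $e^{O(N)}$ and a common denominator of size $e^{O(N)}$.

Call a nonzero polynomial *ternary* if its coefficients lie in $\{0,\pm1\}$.

**Lemma 1.** *There is a ternary $g\in(f_1,f_2)\mathbb Q[\Gamma]$ with $gF=0$.*

*Proof.* There are $2^{N^{s+2}}$ polynomials with coefficients $0,1$ supported in $[0,N)^{s+2}$. By (2), they have at most $e^{O(N^{s+1})}$ residues. For large $N$, two of them therefore differ by a ternary $g_1\in(f_1,f_2)\mathbb Q[\Gamma]$. Then $Dg_1F=0$ for some integer $D\ge1$.

The ring $\mathbb F_p[\Gamma]$ has dimension $k+1$. So for each prime $p$, some element of $\mathbb Z[\Gamma]$ kills $F$ and is nonzero modulo $p$. Adding translates with disjoint supports gives an $h$ that kills $F$ and is nonzero modulo every prime dividing $D$. By Gauss's lemma, multiplication by $h$ is injective on $(\mathbb Z/D)[\Gamma]$. Hence polynomials supported in $[0,N)^{s+2}$ have at most $D^{O(N^{s+1})}$ residues modulo $(D,h)$.

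For any fixed integer $b\ge1$, the pigeonhole principle now gives a ternary $g_2\in(D,h)$ supported in $b\Gamma$. If $b$ is large, then $g=g_1g_2$ is ternary. It kills $F$ because both $D$ and $h$ kill $g_1F$. ∎

### 3.2. Prediction from a half-space

**Lemma 2.** *Let $\Delta\cong\mathbb Z^n$, $n\ge1$, be a subgroup of $\Gamma$, and let $\mathcal A$ be a $\Delta$-invariant $\sigma$-algebra. Suppose $DF$ and $hF$ are $\mathcal A$-measurable, for an integer $D\ge1$ and a ternary $h\in\mathbb Z[\Delta]$. Then*
$$H\big((y(z))_{z\in\Delta,\,|z|\le N}\mid\mathcal A\big)=o(N^{n-1}).$$

Given $\mathcal A$, each $y(z)$ has at most $D$ possible values, so this is an ordinary conditional entropy.

*Proof.* We begin with an observation.

$(*)$ *Suppose $\mathcal B\supset\mathcal A$ is invariant under some $a\in\Delta\setminus\{0\}$, and $h_0F$ is $\mathcal B$-measurable for a ternary $h_0\in\mathbb Z[u^{\pm a}]$. Then $F$ is $\mathcal B$-measurable.*

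Indeed, the ring $\mathbb Z[u^{\pm a}]/(D,h_0)$ is finite, so $u^{ja}=1$ in it for some $j\ge1$. Thus $e(y(ija)-y(0))$ is $\mathcal B$-measurable for every $i$. The averages of these functions over $i$ converge in $L^2$ to $c\,e(-y(0))$. Since $c\neq0$, this proves $(*)$.

The case $n=1$ follows by taking $\mathcal B=\mathcal A$. Now let $n\ge2$. Order $\Delta$ by Euclidean norm, breaking ties arbitrarily, and apply the chain rule. Note that $z+b$ precedes $z$ if $2\langle z,b\rangle+|b|^2<0$.

Let $\mathcal H$ be the finite set of hyperplanes $(p-p')^\perp$, for distinct $p,p'\in\operatorname{supp}h$. Suppose $z$ is farther than a suitable constant from all of them. Let $p$ maximize $\langle z,\cdot\rangle$ on $\operatorname{supp}h$. Then all sites $z+p'-p$ with $p'\ne p$ precede $z$. Since $h$ is ternary, $y(z)$ is determined by $\mathcal A$ and the preceding values. This leaves $O(N^{n-1})$ *exceptional* sites.

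Let $\omega$ be a unit vector lying in exactly one hyperplane $a^\perp\in\mathcal H$, with $a$ primitive. The $\omega$-maximal terms of $h$ lie on a line parallel to $a$. Hence $(*)$ applies to
$$\mathcal B=\mathcal A\vee\sigma\big(y(b):b\in\Delta,\ \langle\omega,b\rangle<0\big).$$
Given $\eta>0$, there is therefore a finite $S_\omega\subset\{\langle\omega,\cdot\rangle<0\}$ with $H(y(0)\mid\mathcal A,\,y|_{S_\omega})<\eta$. If $|z|$ is large and $z/|z|$ is near $\omega$, all of $z+S_\omega$ precedes $z$.

Fix $\gamma>0$. The unit vectors in $\bigcup\mathcal H$ at distance at least $\gamma$ from all pairwise intersections of hyperplanes form a compact set. So, with finitely many exceptions, an exceptional site whose direction is $2\gamma$-far from these intersections contributes less than $\eta$. The other exceptional sites number $O((\gamma N+1)N^{n-2})$, and each contributes at most $\log D$. The total is
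$$O\big((\eta+\gamma)N^{n-1}\big)+O_{\eta,\gamma}(N^{n-2}).$$
Since $\eta$ and $\gamma$ are arbitrary, the lemma follows. ∎

**Lemma 3.** *For each $\omega\in\mathbb Z^2\setminus\{0\}$, the value $y(0)$ is almost surely determined by the restriction of $y$ to*
$$P_\omega=\{(x,m):\langle\omega,m\rangle<0\}\cup\{(x,0):x<_{\rm lex}0\}.$$

*Proof.* Let $\mathcal A$ be generated by the rows with $\langle\omega,m\rangle<0$. Let $\Delta=\{(x,m):\langle\omega,m\rangle=0\}$, which has rank $s+1$. Some $\omega_i$ is nonzero, and the relation $f_i$ makes a nonzero integer multiple of $F$ measurable with respect to $\mathcal A$. The $\omega$-maximal part of $g$, translated into $\Delta$, supplies the polynomial $h$ in Lemma 2.

Thus $y|_{[0,N)^s\times\{0\}}$ has conditional entropy $o(N^s)$ given $\mathcal A$. By the chain rule, this entropy is at least $N^sH(y(0)\mid y|_{P_\omega})$. ∎

### 3.3. The noise

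Let $W=\{0,\dots,N-1\}^s$. Let $V$ be the space of real fields on $\Gamma$ that are $N$-periodic in each coordinate of $x$ and are killed by $f_1$ and $f_2$. Such a field is freely determined by its values on $W\times Q$, so $\dim V=r|W|$. Every $v\in V$ satisfies $gv=0$. Write
$$|v|_m^2=\sum_{x\in W}v(x,m)^2 .$$
When $s=0$, the set $W$ is a point, and all boundary terms $o(|W|)$ below are zero.

**Lemma 4.** *For $v\in V$, $m,a\in\mathbb Z^2$ and any integer $L\ge1$,*
$$|v|_m^2\le\frac{r^2}{L}\sum_{|l|\le rL}|v|_{m+la}^2 .$$

*Proof.* Take the finite Fourier transform in $x$. Each component $\hat v:\mathbb Z^2\to\mathbb C$ lies in a translation-invariant space of dimension $r$. Apply the Cayley–Hamilton theorem to translation by $a$, and solve for a term whose coefficient has largest modulus. This bounds $|\hat v(m)|$ by a sum of $r$ terms $|\hat v(m+ia)|$, with distinct $i$ satisfying $0<|i|\le r$. Cauchy–Schwarz and Parseval give
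$$|v|_m^2\le r\sum_{0<|i|\le r}|v|_{m+ia}^2 .$$
Replace $a$ by $ja$ and average over $1\le j\le L$. Each $l=ij$ occurs at most $r$ times. ∎

**Lemma 5.** *Let $B\subset\mathbb Z^2$ be a finite set containing $Q$. There are weights $\kappa_m\ge0$, $m\in B$, with $\sum\kappa_m\le2r$, such that $q(v)=\sum\kappa_m|v|_m^2$ is positive definite on $V$ and the following holds. The Gaussian $w\in V$ with density proportional to $\exp(-q/2\varepsilon^2)$ satisfies*
$$\mathbb E\,w(x,m)^2\le\varepsilon^2\qquad(m\in B).$$

*Proof.* Maximize
$$|W|^{-1}\log\det q-\sum_{m\in B}\kappa_m$$
subject to $\kappa\ge1_Q$. The constraint makes $q$ positive definite. A maximum exists because the first term grows only logarithmically.

The derivative of the first term in $\kappa_m$ is the variance $\beta_m$ of $w(x,m)$ for $\varepsilon=1$. It is independent of $x$ by translation invariance. At a maximum, $\beta_m\le1$, with equality whenever $\kappa_m>1_Q(m)$. Moreover $\sum\kappa_m\beta_m=\dim V/|W|=r$. Hence $\sum(\kappa_m-1_Q(m))\le r$. ∎

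We apply Lemma 5 to the first of the two discs
$$B=\{m:|m|\le\rho\},\qquad B^+=\{m:|m|\le\rho+2\},$$
where $\rho$ is large. From now on, $C$ denotes constants depending only on $f_1,f_2,g$ and $c$.

Every $m\in B^+$ is within distance $C$ of some $m'$ with $m'+Q\subset B$. So (2) has two consequences.

* **(B1)** $\mathbb E\,w(x,m)^2\le C\varepsilon^2$ for all $m\in B^+$.
* **(B2)** There is an integer $D\ge1$, independent of $\rho$ and $N$, with the following property. If $v:\Gamma\to\mathbb T$ is killed by $f_1$ and $f_2$, and $m\in B^+$, then $Dv(x,m)$ is determined by $v$ on $\{x':|x'-x|\le C\}\times B$.

We also need long progressions nearly tangent to the disc.

* **(B3)** If $\rho$ is large in terms of $L$, then for each $m$ with $|m|\le\rho+1$ there is $a\in\mathbb Z^2\setminus\{0\}$ such that $m+la\in B^+$ for all $|l|\le rL$.

To see this, use Minkowski's theorem to choose $a\ne0$ with $|\langle a,m\rangle|\le|m|/(2rL)$ and $|a|\le CL$. Then $|m+la|^2\le|m|^2+|m|+CL^4\le(\rho+2)^2$ for large $\rho$.

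### 3.4. Two estimates

Take $w$ independent of $y$. Let $W''\subset W'\subset W$ be cubes obtained by removing boundary layers of widths independent of $N$. Assume that $W'$ contains the neighbourhood of $W''$ required in (B2). Define the $\mathbb T$-valued observations
$$Z=(y+w)|_{W'\times B},\qquad Z^+=(y+w)|_{W''\times B^+}.$$
Terms $o(|W|)$ refer to $N\to\infty$ with all other parameters fixed.

**Lemma 6.** *Let $\eta>0$. If $\varepsilon$ is small enough and $\rho$ is large enough, both in terms of $\eta$, then*
$$H(Z^+\mid Z)\le C\eta|W|+o(|W|).$$

*Proof.* Reveal the rows of $B^+\setminus B$ in order of increasing norm, and reveal each row lexicographically. By (B2), each new value has at most $D$ possibilities given $Z$, spaced $1/D$ apart. Sites within a fixed distance of the boundary of $W''$ therefore contribute $o(|W|)$ in total. Consider the other sites.

Let $\bar S$ be the projection of $\operatorname{supp}g$ to $\mathbb Z^2$. Suppose $m$ is farther than a suitable $C$ from every line $(p-p')^\perp$, for distinct $p,p'\in\bar S$. If $p$ maximizes $\langle m,\cdot\rangle$ on $\bar S$, then $|m+p'-p|<|m|$ for all $p'\neq p$. The lexicographically last term of $g$ in row $p$ has coefficient $\pm1$. Hence the relation $g(y+w)=0$ determines the value at $(x,m)$ from earlier values.

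At most $C$ rows of the annulus $B^+\setminus B$ remain. Each lies within distance $C$ of a ray $\mathbb R_+\omega$, where $\omega$ belongs to a fixed finite subset of $\mathbb Z^2\setminus\{0\}$.

Let $\eta'>0$. By Lemma 3, for each such $\omega$ there are a finite $S\subset P_\omega$ and a continuous $\Phi:\mathbb T^S\to\mathbb T$ such that $\Phi(y|_S)$ is within $1/(4D)$ of $y(0)$ with probability at least $1-\eta'$. By uniform continuity and (B1), if $\varepsilon$ is small, then $\Phi((y+w)|_{n+S})$ is at distance less than $1/(2D)$ from $(y+w)(n)$ with probability at least $1-2\eta'$. This holds at every site $n$ for which all the rows involved lie in $B^+$.

If $\rho$ is large and $n$ lies in a remaining row near $\mathbb R_+\omega$, all sites of $n+S$ have already been revealed. So the value at $n$ can be guessed with error probability at most $2\eta'$. For small $\eta'$, Fano's inequality bounds its conditional entropy by $\eta$. There are at most $C|W|$ such sites. ∎

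**Lemma 7.** *Let $\hat w=\mathbb E(w\mid Z,Z^+)\in V$. If $\rho$ is large enough in terms of $\varepsilon$, then for $|m|\le\rho+1$,*
$$\mathbb E\,|w-\hat w|_m^2\le C\varepsilon^6|W|+o(|W|).$$

*Proof.* Since $\sigma$ is integrable, we can choose $L$ with
$$L^{-1/2}+\int(\sigma-\sqrt L)_+\le\varepsilon^6 .$$
Take $a$ from (B3), and put $S=W\times\{m+la:|l|\le rL\}$. Let $P$ be the orthogonal projection of $\mathbb R^S$ onto $V|_S$, extended complex-linearly. Its rank is at most $r|W|\le|S|/L$.

On $S$, consider
$$U=\frac1{2\pi}\operatorname{Im}\frac{e(y+w)}{c}
=\frac{\sin2\pi w}{2\pi}+\frac1{2\pi}\operatorname{Im}\frac{\zeta\,e(w)}{c}.$$
By (B1) and the Gaussian sixth moment,
$$\mathbb E\Big\|\frac{\sin 2\pi w}{2\pi}-w\Big\|^2_{\ell^2(S)}\le C\varepsilon^6|S|.$$

Split $\sigma=\min(\sigma,\sqrt L)+(\sigma-\sqrt L)_+$. This writes the covariance matrix of $\zeta|_S$ as a sum of two positive semidefinite matrices. The first has norm at most $\sqrt L$, and the second has trace $|S|\int(\sigma-\sqrt L)_+$. Conditionally on $w$, multiplication by $e(w)$ conjugates both matrices by a diagonal unitary. Since $w$ is independent of $\zeta$,
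$$\mathbb E\|P(\zeta e(w))\|^2\le\sqrt L\,\operatorname{rank}P+|S|\int(\sigma-\sqrt L)_+\le\varepsilon^6|S|.$$
As $P(w|_S)=w|_S$, we obtain $\mathbb E\|PU-w\|_{\ell^2(S)}^2\le C\varepsilon^6|S|$.

The field $U$ is bounded by $1/(2\pi|c|)$. Replacing it by zero where $x\notin W''$ therefore gives a $Z^+$-measurable estimator of $w|_S$, with mean square error at most $C\varepsilon^6|S|+o(|W|)$. The conditional expectation $\hat w$ does at least as well. Now apply Lemma 4 to $w-\hat w\in V$, using $|S|=(2rL+1)|W|$. ∎

### 3.5. Moving the cylinder

Fix a finite partition $\alpha$ of $\mathbb T$ into arcs whose endpoints are not atoms of the law of $F$. Let $h(\alpha)$ be the entropy of the process $\alpha(y(\cdot))$ on $\Lambda_0\oplus\mathbb Z\mathbf e_1$. It suffices to prove $h(\alpha)=0$.

Choose parameters in the following order.

1. Fix $\eta>0$.
2. Choose $\varepsilon$ small enough for Lemma 6, with $\varepsilon^4\le\eta$. Require also that $H(\alpha(F)\mid F+\xi)\le\eta$ for every independent centred Gaussian $\xi$ of variance at most $\varepsilon^2$.
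3. Choose $\rho$ large enough for Lemmas 6 and 7, and then an integer $b$ large in terms of $\rho$.
4. Fix a number of steps $n$. Finally, let $N\to\infty$.

For $0\le j\le n$, put $W_j=[b(j+1),N-b(j+1))^s\cap\mathbb Z^s$. Let $w_j$ be a copy of $w$ translated by $j\mathbf e_1$, with quadratic form
$$q_j(v)=\sum_{m\in B}\kappa_m|v|^2_{m+j\mathbf e_1}.$$
Take $y,w_0,\dots,w_n$ independent. Define
$$Z_j=(y+w_j)|_{W_j\times(B+j\mathbf e_1)},$$
and, for $j<n$,
$$Z_j^+=(y+w_j)|_{W_{j+1}\times(B^++j\mathbf e_1)} .$$

**One step.** Let $\mathcal G_j=\sigma(Z_j,Z_j^+)$ and $\hat w_j=\mathbb E(w_j\mid\mathcal G_j)$. The domain of $Z_{j+1}$ lies in that of $Z_j^+$. On it,
$$Z_{j+1}=(Z_j^+-\hat w_j)+\big(w_{j+1}+\hat w_j-w_j\big)\pmod 1 .$$
The first bracket is $\mathcal G_j$-measurable. By (1), Lemma 7 and $\sum\kappa_m\le2r$,
$$I(y;Z_{j+1}\mid\mathcal G_j)\le\frac{\mathbb E\,q_{j+1}(\hat w_j-w_j)}{2\varepsilon^2}\le C\varepsilon^4|W|+o(|W|).$$
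Together with Lemma 6, this gives
$$I(y;Z_{j+1}\mid Z_j)\le H(Z_j^+\mid Z_j)+I(y;Z_{j+1}\mid\mathcal G_j)\le C\eta|W|+o(|W|).\tag{3}$$

**The first observation.** We claim that
$$I(y;Z_0)\le C_*|W|,\tag{4}$$
where $C_*$ may depend on $\varepsilon$ and $\rho$, but not on $n$ or $N$.

Let $B'\supset B$ be a square. Partition $\mathbb T$ into finitely many arcs of length at most $\delta$, where $\delta\|f_i\|_1<1$ for $i=1,2$. Let $\mathcal Q$ record the arcs containing the values of $y$ on $W\times B'$. Then $H(\mathcal Q)=O_\rho(|W|)$.

In each atom of $\mathcal Q$, choose a representative field $y^*$ killed by $f_1$ and $f_2$. On $W\times B'$, the difference $y-y^*$ lifts to a real field $v'$ with $|v'|\le\delta$. Wherever $f_iv'$ is defined, it is an integer of modulus less than one, so it vanishes.

Let $v\in V$ agree with $v'$ on $W\times Q$. Since $b$ is large, the recurrences give $v=v'$ on $W_0\times B'$. By (2), $q(v)=O_\rho(|W|)$. Now $Z_0=y^*+v+w_0$ on its domain, so (1) gives
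$$I(y;Z_0)\le H(\mathcal Q)+\frac{\mathbb E\,q(v)}{2\varepsilon^2}.$$
This proves (4).

**Conclusion.** The $Z_j$ are conditionally independent given $y$. Hence
$$I(y;Z_{j+1}\mid Z_0,\dots,Z_j)\le I(y;Z_{j+1}\mid Z_j).$$
By the chain rule, (3) and (4),
$$I(y;Z_0,\dots,Z_n)\le(C_*+Cn\eta)|W|+o(|W|).$$

For $x\in W_n$, the choice of $\varepsilon$ gives $H(\alpha(y(x,j\mathbf e_1))\mid Z_j)\le\eta$. The entropy of a stationary process is at most its normalized entropy on any box. Therefore
$$(n+1)|W_n|\,h(\alpha)\le(C_*+Cn\eta)|W|+(n+1)\eta|W|+o(|W|).$$
Letting $N\to\infty$ and then $n\to\infty$ gives $h(\alpha)\le C\eta$. Since $C$ does not depend on $\eta$, we conclude that $h(\alpha)=0$. This proves Theorem D. ∎

## 4. Rigidity

In the next two statements, $X$ is a mixing algebraic action with dual $M$. Mixing implies that $\mathbb Z^d$ acts freely on $M\setminus\{0\}$, so $X$ has Lebesgue spectrum.

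**Lemma 8.** *Let $1\le j\le d$, let $\chi\in M\setminus M_{j-1}$, and let $J$ be an ideal with $\dim R/J\le j$. There is a subgroup $\Lambda$ of rank $j$, adapted to $J$, such that $e(\chi)\perp L^2(\Pi_\Lambda)$.*

*Proof.* Choose $\chi'\in R\chi$ whose annihilator is a prime $\mathfrak p$ of dimension at least $j$. Put $A=(R/J)\otimes\mathbb Q$, so that $\dim A\le j-1$.

We construct subgroups $\mathbb Z^d=\Gamma_d\supset\dots\supset\Gamma_{j-1}$, with $\Gamma_i$ of rank $i$, such that $A$ is finite over $\mathbb Q[\Gamma_i]$. Let $\tau_i$ be the transcendence degree of the field generated by $\Gamma_i$ in $\operatorname{Frac}(R/\mathfrak p)$. We also arrange that $\tau_{i-1}=\min(\tau_i,i-1)$.

Suppose $\Gamma_i$ is given, with $i\ge j$. Some nonzero $f\in\mathbb Q[\Gamma_i]$ vanishes in $A$. If $\tau_i<i$, choose also a nonzero Laurent polynomial $f'$ in $\Gamma_i$, over the prime field, that vanishes in $\operatorname{Frac}(R/\mathfrak p)$. Let $\ell:\Gamma_i\to\mathbb Z$ be a surjective homomorphism that is injective on the supports of the chosen polynomials. Put $\Gamma_{i-1}=\ker\ell$.

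Viewed as polynomials in one variable over the group ring of $\Gamma_{i-1}$, the chosen polynomials have invertible extreme coefficients. This gives the required finiteness, and gives $\tau_{i-1}=\tau_i$ if $\tau_i<i$. If $\tau_i=i$, then $\tau_{i-1}=i-1$ automatically.

The subgroup $\Lambda=\Gamma_j$ is adapted to $J$. Since $\tau_j=\min(\tau_d,j)$, the prime $\mathfrak p\cap\mathbb Z[\Lambda]$ has dimension at least $j$. By (E2), $\chi'$ is not $\Pi_\Lambda$-measurable. The $\Pi_\Lambda$-measurable characters form an $R$-submodule, so $\chi$ is not among them either. Orthogonality follows from (E3). ∎

The next proposition is the measurable substitute for van Kampen's theorem.

**Proposition 9.** *Let $F:X\to\mathbb T$ be measurable with $\dim F\le k$, where $0\le k\le d-1$. Then the Fourier support of $e(F)$ lies in $M_k$. If $k\ge1$, it lies in a single coset of $M_{k-1}$. In that case*
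$$F=\chi+F',$$
*where $\chi\in M_k$ and $F'$ factors through $X/X_{k-1}$.*

*Proof.* Let $\Lambda$ have rank $k+1$. The law of $(u^nF)_{n\in\Lambda}$ is an invariant measure on the dual of $\mathbb Z[\Lambda]F$. By (E1), it has zero entropy. Thus $F$ is $\Pi_\Lambda$-measurable for every such $\Lambda$. Lemma 8 with $j=k+1$ gives the first assertion.

Now let $k\ge1$. Choose $\chi$ in the Fourier support of $e(F)$, and set $F'=F-\chi$. Then $\dim F'\le k$ and $\mathbb E\,e(F')\ne0$. By Theorem D, $F'$ is $\Pi_\Lambda$-measurable for every rank-$k$ subgroup adapted to $\operatorname{Ann}(F')$. Lemma 8 with $j=k$ shows that the Fourier support of $e(F')$ lies in $M_{k-1}$. ∎

**Proof of Theorem A.** Let $M'=\widehat Y$. For $\psi\in M'_k$, the function $\psi\circ\phi$ has dimension at most $k$. Proposition 9 gives a unique class $\chi+M_{k-1}\in M_k/M_{k-1}$ such that
$$\psi(\phi(x+h))=\psi(\phi(x))+\chi(h)$$
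for every $h\in X_{k-1}$ and almost every $x$.

By uniqueness, this class depends $R$-linearly on $\psi$. It vanishes for $\psi\in M'_{k-1}$, by the first assertion of Proposition 9. We obtain a homomorphism
$$M'_k/M'_{k-1}\longrightarrow M_k/M_{k-1}.$$
Since $M'$ is countable, its dual $\theta_k$ satisfies the required identity.

Suppose $\phi$ is a conjugacy. Then $Y$ is mixing, and the same construction applies to $\phi^{-1}$. Write $\psi\circ\phi=\chi+F'$ as in Proposition 9. Then
$$\psi=\chi\circ\phi^{-1}+F'\circ\phi^{-1}.$$
The last term factors through $Y/Y_{k-1}$, because $\chi'\circ\phi^{-1}$ does so for every $\chi'\in M_{k-1}$. By this and symmetry, the homomorphisms induced by $\phi$ and $\phi^{-1}$ are mutually inverse. ∎

**Proof of Corollary B.**

(1) The modules $M_k/M_{k-1}$ are invariants by Theorem A. Localizing at a prime of dimension $k$ kills $M_{k-1}$. So the associated primes of $M$ of dimension $k$ are exactly the associated primes of $M_k/M_{k-1}$ of dimension $k$.

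(2) Suppose $X_{k-1}=X$ and $X_k=0$, and let $\phi:X\to Y$ be a factor map. Then $Y$ is mixing. By (E1), $X$ has zero entropy for every subgroup of rank $k+1$, and hence so does $Y$. Lemma 8, applied to $Y$, gives $Y_k=0$. By Theorem A, $\phi-\theta_k$ is invariant almost everywhere under each translation of $X$. It is therefore almost everywhere constant.

(3) For such a product, $M\cong\bigoplus_kM_k/M_{k-1}$. Apply (1). ∎

**Proof of Theorem C.** The group $H$ is the annihilator of $\{\psi\in\widehat Y:\int e(\psi)\,d\mu\ne0\}$. These characters therefore generate the Borel $\sigma$-algebra of $Y/H$. Each is $\Pi_\Lambda$-measurable by Theorem D, which proves the first assertion.

Suppose $\widehat Y=R/J$ with $J$ prime, and $\mu$ is not Haar measure. Then $\widehat H$ is a proper quotient of $R/J$, so it has dimension at most $k-1$. By (E1), $H$ has zero topological entropy for $\Lambda$. The standard fibre entropy inequality for the $\Lambda$-action now gives
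$$h_\mu(Y)\le h_\mu(Y/H)+h_{\rm top}(H)=0. \qquad ∎$$

## References

[AP] R. L. Adler and R. Palais, *Homeomorphic conjugacy of automorphisms on the torus*, Proc. Amer. Math. Soc. 16 (1965), 1222–1225.

[Ar] D. Z. Arov, *Topological similitude of automorphisms and translations of compact commutative groups*, Uspehi Mat. Nauk 18 (1963), 133–138.

[B1] S. Bhattacharya, *Orbit equivalence and topological conjugacy of affine actions on compact abelian groups*, Monatsh. Math. 129 (2000); arXiv:math/9903164.

[B2] S. Bhattacharya, *Zero-entropy algebraic $\mathbb Z^d$-actions that do not exhibit rigidity*, Duke Math. J. 116 (2003), 471–476.

[B3] S. Bhattacharya, *Isomorphism rigidity of commuting automorphisms*, Trans. Amer. Math. Soc. 360 (2008), 6319–6329.

[BS] S. Bhattacharya and K. Schmidt, *Homoclinic points and isomorphism rigidity of algebraic $\mathbb Z^d$-actions on zero-dimensional compact abelian groups*, Israel J. Math. 137 (2003).

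[BW] S. Bhattacharya and T. Ward, *Finite entropy characterizes topological rigidity on connected groups*, Ergodic Theory Dynam. Systems 25 (2005), 365–373.

[E] M. Einsiedler, *Isomorphism and measure rigidity for algebraic actions on zero-dimensional groups*, Monatsh. Math. 144 (2005), 39–69.

[EL] M. Einsiedler and E. Lindenstrauss, *Rigidity properties for commuting automorphisms on tori and solenoids*, Ergodic Theory Dynam. Systems 42 (2022); arXiv:2101.11120.

[EW] M. Einsiedler and T. Ward, *Isomorphism rigidity in entropy rank two*, Israel J. Math. 147 (2005); arXiv:math/0309161.

[KKS] A. Katok, S. Katok and K. Schmidt, *Rigidity of measurable structure for $\mathbb Z^d$-actions by automorphisms of a torus*, Comment. Math. Helv. 77 (2002), 718–745.

[KS] B. Kitchens and K. Schmidt, *Isomorphism rigidity of irreducible algebraic $\mathbb Z^d$-actions*, Invent. Math. 142 (2000), 559–577.

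[KW] J. Kiefer and J. Wolfowitz, *The equivalence of two extremum problems*, Canad. J. Math. 12 (1960), 363–366.

[L] R. Lyons, *On measures simultaneously 2- and 3-invariant*, Israel J. Math. 61 (1988), 219–224.

[LSW] D. Lind, K. Schmidt and T. Ward, *Mahler measure and entropy for commuting automorphisms of compact groups*, Invent. Math. 101 (1990), 593–629.

[R] D. J. Rudolph, *$\times2$ and $\times3$ invariant measures and entropy*, Ergodic Theory Dynam. Systems 10 (1990), 395–406.

[RS] D. J. Rudolph and K. Schmidt, *Almost block independence and Bernoullicity of $\mathbb Z^d$-actions by automorphisms of compact abelian groups*, Invent. Math. 120 (1995), 455–488.

[S] K. Schmidt, *Dynamical Systems of Algebraic Origin*, Birkhäuser, 1995.
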